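# Spontaneous stochasticity in the inviscid limit of the fractional KPZ equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the vanishing-viscosity limit of the one-dimensional KPZ equation, that is, the strong-coupling limit of the parabolic Anderson model. The noise is white in time and fractional in space, with spectral density $|k|^{1-2H}$. We prove that the nature of this limit changes at $H=1$.

For $1<H<2$, the centered solutions are relatively compact in $L^2(\Omega)$, so that every limit is a function of the noise. For $\frac34<H<1$, they remain tight and correlated with the noise, but no limit is a function of the noise: conditionally on the entire forcing, the height and its increments have atomless laws. In particular, no choice of counterterms and no subsequence gives convergence in probability.

The mechanism is a butterfly effect. A perturbation of the forcing, of vanishing relative size and vanishing correlation length, changes the solution by an amount of order one, which we compute to leading order. The proofs rest on Gaussian integration by parts along shears and on an estimate for the excursions between two directed polymers in the same environment.

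# Part I. Introduction and main results

## 1. Introduction

### 1.1. Directed polymers and the loss of predictability

Deya [De] constructs the parabolic Anderson model with fractional noise and identifies it with the limit of a directed polymer at intermediate disorder. The renormalized approximations converge on the Gaussian space of the noise, so the limiting field is a function of that noise.

A polymer at fixed temperature requires a further limit. The logarithm of the partition field solves a KPZ equation, and its gradient solves a forced Burgers equation. When the noise has sufficiently long-range correlations, observing these equations at large scales amounts to keeping the noise fixed and sending the viscosity to zero. Medina, Hwa, Kardar and Zhang [MHKZ] predicted that this regime is governed by a fixed point different from the usual KPZ one. We ask whether that limit can also be constructed as a function of the noise.

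For smooth forcing it can: the inviscid limit is the unique entropy solution (see [EKMS, BL]). Lorenz [Lo] suggested that flows with many active scales behave differently. An error made at an arbitrarily small scale would reach the largest scales in finite time, and the inviscid limit would stay random when all its data are prescribed. This is now called Eulerian *spontaneous stochasticity* [BMEG]. We show that it occurs for the Burgers equation with fractional forcing, and we locate the index at which it stops.

### 1.2. The model and the main result

For $\nu>0$, consider

$$\partial_tU^\nu=\tfrac\nu2\Delta U^\nu+\nu^{-1}U^\nu\dot W,\qquad U^\nu_0\equiv1,\qquad h^\nu=\nu\log U^\nu. \tag{1.1}$$

The Gaussian noise $\dot W$ is white in time, and its spatial spectral density is a multiple of $|k|^{1-2H}$. Formally, up to a constant counterterm,

$$\partial_th^\nu=\tfrac\nu2\Delta h^\nu+\tfrac12(\partial_xh^\nu)^2+\dot W .$$

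Each $h^\nu$ is a function of $\dot W$. Theorem 2.1 states that $h^\nu-\mathbb Eh^\nu$ has limit points as $\nu\downarrow0$, and that they behave as follows.

* For $1<H<2$, each of them is a function of $\dot W$.
* For $\frac34<H<1$, none of them is. The noise accounts for a fraction of the variance that is bounded away from both $0$ and $1$.

### 1.3. Related work

The growth exponent $H/(3-H)$ and the threshold $H=\frac34$ are predictions of [MHKZ]; see also [JTF]. For covariances decaying like $|x|^{2H-2}$, Lacoin [La] proved the predicted lower bound on the wandering exponent, and the upper bound $\frac34$. Dembin, Elboim and Peled [DEP] determined the exponents of a zero-temperature model in the range corresponding to $1<H<2$. These works concern the size of the fluctuations, and not their dependence on the noise.

Limits that forget their noise entirely are known. This happens in weak-coupling limits with variance blowup [Ha, GT], and for the directed landscape [HP]. Disorder and temperature chaos in solvable models are treated in [GH, GGH], and the link between chaos and superconcentration in [Ch]. Here the coupling is fixed, the model is not solvable, and the forcing remains visible in the limit.

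Spontaneous stochasticity has been proved for a discrete multiscale model in [MR]. For the Burgers equation, Eyink and Drivas [ED] found it for backward particle trajectories, in a velocity field that is itself deterministic.

Several ideas below come from earlier work. Gu and Quastel [GQ] combined Gaussian integration by parts with the exchange of two polymers at their meeting time. Identities between covariance and coalescence in solvable models appear in [RSZZ, GQX]. The bound of Section 6 is the one suggested by the droplet picture of Fisher and Huse [FH]. The use of a record scale, and the improvement of tails by subdivision, are inspired by [BSS]. Section 8 combines the shear argument of [DEP] with the compactness principle of [DMN].

### 1.4. Strategy of the proof

Let $\frac34<H<1$ and $\chi=H/(3-H)\in(\frac13,\frac12)$.

We first need the existence of limit points. The variance of the height is an integral of the interaction between two polymers before they meet. We show that this interaction cannot accumulate at small distances. This step uses $\chi>\frac13$.

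The central estimate concerns two polymers with the same starting point. At a typical time, they are in an excursion of duration about $T$ away from each other with probability at most $\nu T^{-\chi-o(1)}$. A small-scale perturbation of the noise, with variance $u$ per unit time, changes the energy difference along such an excursion by about $\sqrt{uT}$. The polymer therefore moves with probability at most

$$\sqrt u\sum_{T\text{ dyadic}}T^{1/2-\chi-o(1)} .$$

The sum converges because $\chi<\frac12$. For small $u$ the polymer thus stays in place and collects the perturbation, which adds to the height a Gaussian variable of variance close to $u$. This holds however small the scale of the perturbation, while the perturbation itself disappears from the forcing as its scale tends to zero.

### 1.5. Organization of the paper

Section 2 contains the statements. Sections 3 and 4 collect identities and regularity estimates. Section 5 proves the uniform moment bound, Section 6 the excursion estimate, and Section 7 the results for $H<1$. Section 8 treats $H>1$. Short-time estimates are in Appendix A.

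## 2. Setting and main results

### 2.1. The inviscid limit

For $\frac12<H<1$, the noise has covariance

$$\mathbb E[\dot W(t,x)\dot W(s,y)]=\delta_0(t-s)K_H(x-y),\qquad K_H(x)=H(2H-1)|x|^{2H-2},$$

and $U^\nu$ is the Itô solution of (1.1); see [HHNT]. In the notation of [De], $H_0=\frac12$ and $H_1=H$.

For $1<H<2$, the noise is a function of $x$. It vanishes at $x=0$, and $\dot W(\cdot,x)-\dot W(\cdot,y)$ is a white noise in time of intensity $|x-y|^{2H-2}$. In this case $U^\nu$ is the Stratonovich solution

$$U^\nu_t(x)=E_B\exp\Big(\nu^{-1}\int_0^t\dot W(t-s,x+\sqrt\nu B_s)\,ds\Big).$$

We write $\bar Y=Y-\mathbb EY$. Through a countable dense family of test functions, we regard $\dot W$ as a random element of $\mathbb R^{\mathbb N}$.

**Theorem 2.1** (Threshold for spontaneous stochasticity). *Fix $t>0$ and $x\ne y$. Let $G^\nu$ be either $\bar h^\nu(t,x)$ or $\bar h^\nu(t,x)-\bar h^\nu(t,y)$.*

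1. *If $1<H<2$, the family $(G^\nu)_{0<\nu\le1}$ is relatively compact in $L^2(\Omega,\sigma(\dot W),\mathbb P)$.*

2. *If $\frac34<H<1$, then $G^\nu$ stays bounded in every $L^p$, $p<\infty$, as $\nu\downarrow0$. For every limit point in law $(\dot W,G)$ of $(\dot W,G^\nu)$, the conditional law of $G$ given $\dot W$ is almost surely atomless.*

3. *If $\frac34<H<1$ and $G^\nu=\bar h^\nu(t,x)$, then for every such limit point both*
$$\operatorname{Var}\big(\mathbb E[G\mid\dot W]\big)\qquad\text{and}\qquad\mathbb E\big[\operatorname{Var}(G\mid\dot W)\big]$$
*lie between $ct^{2H/(3-H)}$ and $Ct^{2H/(3-H)}$, where $c,C>0$ depend only on $H$.*

In particular, for $\frac34<H<1$, there are no $\nu_n\downarrow0$ and constants $C_n$ for which $h^{\nu_n}(t,x)-C_n$ converges in probability. The statement about increments shows that the same failure affects the Burgers velocity $\partial_xh^\nu$.

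### 2.2. The butterfly effect

Let $\frac34<H<1$, and set

$$\theta=2-2H,\qquad\chi=\frac{2-\theta}{4+\theta},\qquad\zeta=\frac{1+\chi}2=\frac3{4+\theta},\qquad\kappa=3\zeta-2>0 .$$

We shall use the identities $2\chi=1-\theta\zeta$ and $\kappa=1-\zeta(1+\theta)$.

Put $\Gamma_\varrho(x)=e^{-x^2/2\varrho^2}$. Fourier transformation gives $\widehat\Gamma_\varrho\le C\varrho^\theta\widehat K_H$. Hence, for $u\le1$ and $\varrho\le\varrho_0(H)$, we may realize two copies of the noise as

$$\dot W=\dot W_0+\sqrt u\,\eta,\qquad\dot W'=\dot W_0+\sqrt u\,\eta'. \tag{2.1}$$

Here $\dot W_0,\eta,\eta'$ are independent and white in time, and $\eta,\eta'$ have spatial covariance $\Gamma_\varrho$. At every frequency, the spectral density of $\dot W-\dot W'$ is at most $Cu\varrho^\theta$ times that of $\dot W$.

**Theorem 2.2** (Sensitivity to vanishing perturbations). *Let $h^\nu$ and $h'^{\,\nu}$ be driven by $\dot W$ and $\dot W'$. Then*

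$$\lim_{u\downarrow0}\ \sup_{\varrho\le\varrho_0}\ \limsup_{\nu\downarrow0}\ \Big|\frac{\mathbb E|h^\nu(1,x)-h'^{\,\nu}(1,x)|^2}{2u}-1\Big|=0 .$$

### 2.3. Comments and open questions

**Remark 2.3** (Uniqueness). Theorem 2.1 applies to all limit points. We do not prove that they have the same law, in either regime.

**Remark 2.4** (Excluded indices). The critical case $H=1$ is not treated. For $H<\frac34$ the usual KPZ scaling is predicted [MHKZ], so that $\bar h^\nu$ should not be tight.

**Remark 2.5** (Temporal correlations). The proofs use the invariance of the noise under shears. It fails in the range $H_0>\frac12$ studied in [De], where the corresponding question remains open.

# Part II. Proofs

In Sections 3–7 we fix $\frac34<H<1$. We use the norm $\|Y\|_*=\inf\{b>0:\mathbb Ee^{|Y|/b}\le2\}$. The maximum of $n$ variables of norm at most $b$ has norm at most $Cb\log(2n)$.

## 3. Polymer identities

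### 3.1. The regularized model

Let $\mathsf p_v$ be the centered Gaussian density of variance $v$. The model $(\nu,\beta,\varepsilon)$ has viscosity $\nu$ and spatial covariance $R=\beta K_H*\mathsf p_\varepsilon$. Put $\phi=-R'$.

Since $K_H=c\int_0^\infty\mathsf p_v\,v^{-(1+\theta)/2}dv$, the function $\phi$ is odd, and $\phi(x)/x$ is positive and nonincreasing on $(0,\infty)$. In particular, $\phi$ is subadditive on $[0,\infty)$. The same formula gives, uniformly in $\varepsilon$,

$$R(x)\le C\beta x^{-\theta},\quad\phi(x)\le C\beta x^{-1-\theta}\quad(x>0),\qquad\phi(x)\ge c\beta x^{-1-\theta}\quad(x\ge\sqrt\varepsilon). \tag{3.1}$$

A *slab* is a set $[s,s']\times\mathbb R$. A path $X$ in it has energy $\mathcal H(X)=\int_s^{s'}\dot W(r,X_r)dr$. Let $P_{a,b}$ be the law of the Brownian bridge of diffusivity $\nu$ from $(s,a)$ to $(s',b)$, and define

$$F(s,a;s',b)=\nu\log E_{a,b}\,e^{\mathcal H/\nu-R(0)(s'-s)/2\nu^2},\qquad L=F+\nu\log\mathsf p_{\nu(s'-s)}(b-a).$$

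The field $F(s,\cdot\,;s',\cdot)$ is stationary on $\mathbb R^2$, because affine shears preserve the law of the noise. We write $F_T=F(0,0;T,0)$.

For a finite measure $\mu$ on $\mathbb R^2$, the polymer with *boundary measure* $\mu$ is the probability measure $\langle\cdot\rangle_\mu$ proportional to $e^{\mathcal H/\nu}\int P_{a,b}\,\mu(da,db)$. Its free energy is $L_\mu=\nu\log\int e^{F/\nu}d\mu$.

The *free polymer* from $(s,a)$ runs until time $1$, with Wiener measure as reference. Its free energy is denoted by $g(s,a)$. Free polymers are continuous strong Markov processes with common transition kernels. After reversal of time, $g(0,x)$ is the regularized version of $h^\nu(1,x)$.

Conditionally on the noise outside a slab, the restriction of a polymer to that slab is a polymer with deterministic boundary measure and the same free energy. We write $\mathbb E_{\rm slab}$ for this conditional expectation.

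Distinct paths inside $\langle\cdot\rangle$ are sampled independently in the same noise. We write $\mathbf E=\mathbb E\langle\cdot\rangle$, and norms of path functionals refer to the associated probability $\mathbf P$. For fixed $\varepsilon$, partition functions have all positive and negative moments, which justifies the differentiations below.

Finally, measure time in units of $t$, energy in units of $At^\chi$, and space in units of $A^{1/2}t^\zeta$. This changes the model according to

$$(\nu,\beta,\varepsilon)\longmapsto\big(\nu A^{-1}t^{-\chi},\ \beta A^{-2-\theta/2},\ \varepsilon A^{-1}t^{-2\zeta}\big). \tag{3.2}$$

### 3.2. Exchange of paths

Exchanging two Brownian paths after their first meeting that follows a given time preserves both Wiener measure and $\mathcal H(X)+\mathcal H(Y)$. The exchange therefore preserves the joint law of two polymers with the same terminal weight. The same holds backwards in time.

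This is the Karlin–McGregor argument [KM]. It shows that

$$L(s,a';s',\cdot)-L(s,a;s',\cdot)\quad\text{is nondecreasing when }a<a'. \tag{3.3}$$

Consequently, the one-time marginals of a polymer increase stochastically when an endpoint is moved to the right, or when its weight is multiplied by a nondecreasing function. We call this *monotonicity*.

Let $X,Y$ start from $a<b$ and have the same terminal weight. Let $\tau$ be their first meeting time, and put

$$\mathcal K_I=\int_I\phi(Y_r-X_r)\mathbf 1_{\{r<\tau\}}dr\ \ge0 .$$

Since $\phi$ is odd, exchange gives

$$\langle\phi(Y_r-X_r)\rangle=\langle\phi(Y_r-X_r);\,r<\tau\rangle\ge0. \tag{3.4}$$

The function $\mathsf k(a,b)=\langle\mathcal K_I\rangle_{a,b}$ is continuous, by (3.4). It is also subadditive:

$$\mathsf k(a,c)\le\mathsf k(a,b)+\mathsf k(b,c),\qquad a<b<c. \tag{3.5}$$

To see this, run three polymers that move independently until they meet and coalesce afterwards. Each pair is an independent pair up to its meeting time, and $\phi$ is subadditive.

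### 3.3. Shears and integration by parts

Let $\psi$ be continuous and piecewise linear, and let it vanish at both ends of the slab. For a free polymer it need only vanish at the initial time. Set

$$\mathcal A_\psi(X)=\int\psi'\,dX,\qquad c_\psi(X,Y)=\int\psi(r)\phi(Y_r-X_r)\,dr .$$

The shear $S_\lambda:\dot W\mapsto\dot W(r,x+\lambda\psi(r))$ preserves the law of the noise. The Cameron–Martin formula for the path gives

$$\nu\log\langle e^{\lambda\mathcal A_\psi/\nu}\rangle_\mu=\tfrac12\lambda^2\|\psi'\|_2^2+L_\mu\circ S_\lambda-L_\mu. \tag{3.6}$$

**Lemma 3.1** (Integration by parts). *Let $\mu,\mu'$ be deterministic and let $\varphi$ be bounded and Borel. Let $J$ be a deterministic path functional with all moments under the reference measure. Then*

$$\mathbb E\big[L_{\mu'}\langle\mathcal A_\psi\rangle_\mu\big]=\mathbb E\langle c_\psi(X,Y)\rangle_{\mu,\mu'}, \tag{3.7}$$

$$\mathbb E\big[\varphi(L_\mu)\langle J\rangle_\mu\langle\mathcal A_\psi\rangle_\mu\big]=\frac1{2\nu}\mathbb E\big[\varphi(L_\mu)\big\langle(J(Y)-J(X))\,c_\psi(X,Y)\big\rangle_{\mu,\mu}\big]. \tag{3.8}$$

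*Moreover, if $\mathbf E_x$ refers to the free polymers from $(0,0)$ and $(0,x)$, then*

$$\operatorname{Var}g(0,0)=\int_0^\infty\mathbf E_x[\mathcal K_{[0,1]}]\,dx. \tag{3.9}$$

*Proof.* Let $\mathcal H'(X)=\int\psi(r)\partial_x\dot W(r,X_r)dr$. Differentiating (3.6) at $\lambda=0$ gives $\langle\mathcal A_\psi\rangle_\mu=\langle\mathcal H'\rangle_\mu$. The covariance of $\mathcal H'(X)$ and $\mathcal H(Y)$ is $c_\psi(X,Y)$, which is antisymmetric.

Let $\partial_X$ denote differentiation when $\mathcal H(\cdot)$ is shifted in the direction $c_\psi(X,\cdot)$. Gaussian integration by parts, for each fixed $X$, gives

$$\mathbb E[G\langle\mathcal H'\rangle_\mu]=\mathbb E\langle\partial_XG\rangle_\mu+\nu^{-1}\mathbb E\big[G\langle c_\psi(X,X)-c_\psi(X,Y)\rangle_{\mu,\mu}\big].$$

The last term vanishes by antisymmetry. Since $\partial_XL_{\mu'}=\langle c_\psi(X,\cdot)\rangle_{\mu'}$, we obtain (3.7), and also $\langle\partial_XL_\mu\rangle_\mu=0$.

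Next, $\nu\,\partial_X\langle J\rangle_\mu$ is the covariance of $J$ and $c_\psi(X,\cdot)$ under $\langle\cdot\rangle_\mu$. Symmetrization gives (3.8) for smooth $\varphi$. Both sides integrate $\varphi$ against a finite signed measure, so (3.8) extends to Borel $\varphi$.

For $\psi\equiv1$, one has $\partial_xg(0,x)=\langle\mathcal H'\rangle$. The same computation and (3.4) give
$$\partial_x\operatorname{Cov}(g(0,0),g(0,x))=-\mathbf E_x\mathcal K_{[0,1]}\qquad(x>0).$$
This covariance tends to zero as $x\to\infty$, since translations of the noise are mixing. ∎

## 4. Regularity estimates

In this section we assume that, for some $T_0\in(0,1]$ and $A\ge1$,

$$\nu\le T_0^\chi,\qquad\|\bar F_T\|_*\le A\max\big(T^\chi,\ T_0^{\chi-1/4}T^{1/4}\big)\quad(0<T\le1). \tag{$\mathbf H_A$}$$

Constants depend only on $A$ and $H$.

Suppose that the right-hand side of (3.6) has norm $\|\cdot\|_*$ at most $b\ge\nu$, for both $\lambda>0$ and $-\lambda$. Jensen's inequality then gives $\mathbf Ee^{\pm\lambda\mathcal A_\psi/b}\le2$, and hence

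$$\|\mathcal A_\psi\|_*\le Cb/\lambda. \tag{4.1}$$

In particular, consider a free or point-to-point polymer whose centered free energy has norm at most $b\ge\nu$. In the second case, subtract the line that joins its endpoints. Take $\psi'=\mathbf 1_{[r,r']}$, minus its mean in the second case, and $\lambda=\sqrt{b/(r'-r)}$. This yields

$$\|X_{r'}-X_r\|_*\le C\sqrt{b(r'-r)}. \tag{4.2}$$

**Lemma 4.1** (Uniform bounds in a slab). *Fix $a_0\in\mathbb R$ and a slab of length $T\in[T_0,1]$. There is a variable $\Xi\ge0$ with $\|\Xi\|_*\le C$ such that, for all $a,b$,*

$$|\bar F(s,a;s+T,b)|\le T^\chi\Big(\Xi+C\log\big(2+T^{-\zeta}(|a-a_0|+|b-a_0|)\big)\Big).$$

*When $(a,b)$ moves by $d\le T^\zeta$, the increment of $F$ is at most $(dT^{-\zeta})^{1/4}$ times this bound.*

*Proof.* Let $0<x\le T^\zeta$ and set

$$S=\tfrac12T(xT^{-\zeta})^{4/3},\qquad z_0=\sqrt{ST^\chi},\qquad b=T^\chi(xT^{-\zeta})^{1/3}.$$

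Then $xz_0/S=\sqrt2\,b$ and $x\le\sqrt2z_0$.

The function $\Delta(z)=L(0,x;S,z)-L(0,0;S,z)$ is nondecreasing by (3.3). Its mean is at most $xz/S$, and $\|\bar\Delta(z)\|_*\le Cb$ by $(\mathbf H_A)$. A union bound over the points $nz_0$, $n\ge0$, therefore gives
$$\Delta(z)\le Y+Cb(1+|z|/z_0)\quad\text{for all }z,\qquad\|Y\|_*\le Cb .$$

By Jensen's inequality, $L(0,x;T,0)-L(0,0;T,0)\le\langle\Delta(X_S)\rangle$, where $X$ is the polymer from $(0,x)$ to $(T,0)$. By (4.2), $\|X_S\|_*\le Cz_0$. Since $x^2/T\le b$, the positive part of $F(0,x;T,0)-F(0,0;T,0)$ has norm at most $Cb$. This difference has a symmetric law, by stationarity and reflection, so its norm is at most $Cb$.

The same holds in the other variable and at every base point. By Kolmogorov's chaining, the $\frac14$-Hölder norm of $T^{-\chi}\bar F(s,T^\zeta\cdot\,;s+T,T^\zeta\cdot)$ on any square of side $3$ has norm $\|\cdot\|_*$ at most $C$. A union bound over the squares with integer corners concludes the proof. ∎

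**Lemma 4.2** (Free polymers). *Let $X$ be the free polymer from $(s,a)$, let $g=g(s,a)$, and let $T_0\le T\le1-s$.*

1. *One has $\|\bar g\|_*\le C(1-s)^\chi$.*
2. *Let $g'$ be computed in a noise with the same law, equal to the original one outside a slab of length $T$. Then $\|g-g'\|_*\le CT^\chi\log(2/T)$.*
3. *One has $\big\|\sup_{|r-r'|\le T}|X_r-X_{r'}|\big\|_*\le CT^\zeta\log^2(2/T)$.*

*Proof.* (1) Put $\ell=1-s$. Lemma 4.1 gives $|\bar F(s,a;1,b)|\le\ell^\chi(\Xi+C)+(b-a)^2/4\ell$. Gaussian integration yields $|g-\mathbb EF_\ell|\le\ell^\chi(\Xi+C)+\nu$. In particular (4.2) applies, and the $\frac13$-Hölder seminorm of $X$ has bounded norm $\|\cdot\|_*$.

(2) If the slab is $[r,r+T]$, Jensen's inequality gives $g-g'\le\langle(F-F')(r,X_r;r+T,X_{r+T})\rangle$. Apply Lemma 4.1 to $F$ and $F'$, use (4.2), and then exchange the roles of the two noises.

(3) Let $\psi$ be a tent with slopes $\pm1$ on $[r,r+2T]$, and let $\lambda=T^{\zeta-1}$. By (2), (3.6) and (4.1),

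$$\|X_r-2X_{r+T}+X_{r+2T}\|_*\le CT^\zeta\log(2/T).$$

Put $d(T)=\sup_r\|X_{r+T}-X_r\|_*$. For $T\le\ell/3$ it follows that $2d(T)\le d(2T)+CT^\zeta\log(2/T)$. For $T\ge\ell/4$, (4.2) gives $d(T)\le CT^\zeta$, and it also gives (3). Since $\zeta<1$, iteration yields $d(T)\le CT^\zeta\log(2/T)$ for all $T\ge T_0$.

For $T\le\ell/4$, an increment of length at most $T$ is a difference of two increments with lengths in $[T,2T]$. Take the maximum over a grid of mesh $T^3$, and bound the remainder by the $\frac13$-Hölder seminorm. ∎

Now consider a slab $[s,s+3T]$, with $T_0\le T\le\frac13$, and its middle third $I$. The *trapezoid of $I$* is the function $\psi$ that equals $1$ on $I$, vanishes outside the slab, and is linear in between.

Fix a terminal weight at time $s+3T$ that is independent of the noise in the slab, and let $\langle\cdot\rangle_a$ be the polymer from $(s,a)$ with this weight. For an interval $B=[a_-,a_+]$ of length at least $T^\zeta$, set

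$$\mathcal D=\max_{0\le j\le3}\ \sum_\pm\langle|X_{s+jT}-a_-|\rangle_{a_\pm}\ \ge|B| .$$

**Lemma 4.3** (Total interaction across an interval). *There is a random nondecreasing function $\Theta$ on $B$, with $\Theta(a_-)=0$, such that $\langle\mathcal K_I\rangle_{a,b}\le\Theta(b)-\Theta(a)$ for $a<b$ in $B$, and*

$$\mathbb E_{\rm slab}[\Theta(a_+)]\le CT^{-2}\,\mathbb E_{\rm slab}\big[(1+\Xi)\mathcal D^3\big].$$

*Here $\Xi$ is given by Lemma 4.1 with $a_0=a_-$.*

*Proof.* Let $\Theta(a)$ be the supremum of $\sum_i\mathsf k(a_{i-1},a_i)$ over the partitions of $[a_-,a]$. The first property is immediate. By (3.5) and continuity, $\Theta(a_+)$ is the increasing limit of these sums along dyadic partitions.

Let $G(a)$ be the free energy of $\langle\cdot\rangle_a$, and put $\mathsf a(a)=\langle\mathcal A_\psi\rangle_a$ for the trapezoid $\psi$ of $I$. By (3.4) and (3.7),

$$\mathbb E_{\rm slab}\,\mathsf k(a,b)\le\mathbb E_{\rm slab}\big[(G(b)-G(a))\,\mathsf a(a)\big].$$

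The function $T\mathsf a$ is a signed sum of the four functions $a\mapsto\langle X_{s+jT}-a_-\rangle_a$. These are monotone and bounded by $\mathcal D$. Summation by parts therefore gives
$$\mathbb E_{\rm slab}\Theta(a_+)\le CT^{-1}\mathbb E_{\rm slab}[\mathcal D\operatorname{osc}_BG].$$
Finally, for $a,b\in B$ and $s'=s+3T$, Jensen's inequality and Lemma 4.1 give

$$G(b)-G(a)\le\big\langle L(s,b;s',X_{s'})-L(s,a;s',X_{s'})\big\rangle_b\le C(1+\Xi)\mathcal D^2/T,$$

where we used $T^\chi\le\mathcal D^2/T$. ∎

## 5. Existence of limit points

**Proposition 5.1** (Uniform moment bound). *There is $A=A(H)$ such that every model $(\nu,1,\varepsilon)$ with $\nu\le1$ satisfies $(\mathbf H_A)$ with $T_0=\nu^{1/\chi}$.*

For the models $(1,1,\varepsilon)$, set

$$A(t)=\sup_{\varepsilon>0}\ \sup_{T\le t}\ \frac{\|\bar F_T\|_*}{\max(T^{1/4},T^\chi)} .$$

This is finite by Lemma A.1. By (3.2), it suffices to show that it is bounded in $t$.

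Suppose that it is not. We can then choose $\varepsilon_n$ and $t_n\to\infty$ such that $A_n=A(t_n)\to\infty$ and $\|\bar F_{t_n}\|_*\ge\frac12A_nt_n^\chi$. Rescale by (3.2) with $t=t_n$ and $A=A_n$. This multiplies $\mathcal K$ by $A_n^{-3/2}t_n^{-\kappa}$. With $T_0=1/t_n$, and by Lemma A.1(3), the resulting models satisfy

$$(\mathbf H_1),\qquad\nu,\beta,T_0\to0,\qquad\|\mathcal K_I\|_p\le C_pT_0^\kappa\quad\text{for }|I|\le T_0,\ p<\infty. \tag{5.1}$$

They also satisfy $\|\bar F_1\|_*\ge\frac12$. We shall reach a contradiction by showing that (5.1) forces $\|\bar F_1\|_*\to0$.

In this section, limits are taken along the sequence. The paths $X,Y$ are the free polymers from $(0,0)$ and $(0,x)$, with $x>0$. By (3.1) we may assume that $\phi(z)\le z^{-1-\theta}$.

### 5.1. Interaction over a short interval

**Lemma 5.2.** *There is an integer $k$ such that, uniformly in $x$, in $M\ge1$ and along the sequence,*

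$$\mathbf P\big(\mathcal K_I>2kM|I|^{\kappa/2}\text{ for some }k\text{-adic }I\subset[0,1]\text{ with }|I|\ge T_0\big)\le CM^{-3}.$$

*Proof.* Choose an integer $n\ge32/\kappa$, and then $k$ with $(3n+2)k^{-\kappa/2}\le\frac12$. Call $I$ *heavy* if $\mathcal K_I>M|I|^{\kappa/2}$.

For $T=k^{-l}\ge T_0$, put $N=(M/T)^{\kappa/12}$. By Lemma 4.2(3), outside an event of probability $CM^{-3}$, both paths oscillate by at most $NT^\zeta$ on all intervals of length $T$, for all such $T$. We discard that event.

*Step 1: few heavy children.* Suppose that some interval has more than $3n+2$ heavy children of length $T\ge T_0$. We can select $n$ of them, $I_1<\dots<I_n$, that are the middle thirds of nonoverlapping intervals $[s_i,s_i+3T]\subset[0,1]$.

If $Y_{s_i}-X_{s_i}>5NT^\zeta$, then $\mathcal K_{I_i}\le T^{1-\zeta(1+\theta)}=T^\kappa$, and $I_i$ is not heavy. Hence all the points $X_{s_i},Y_{s_i}$ lie in one interval $B$ of length $4(k+6)NT^\zeta$. This interval can be taken from a deterministic family of at most $CM/T$ intervals.

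Fix $B$ and the $I_i$. Let $\Theta_i$ be the total mass given by Lemma 4.3 for the $i$th slab. By the Markov property,

$$\Big\langle\prod_i\mathcal K_{I_i}\mathbf 1_{\{X_{s_i},Y_{s_i}\in B\}}\Big\rangle\le\prod_i\Theta_i .$$

The variable $\Theta_i$ depends on the noise after time $s_i$. Let $\widehat\Theta_i$ be its conditional mean given the noise after time $s_i+3T$. Successive conditioning gives $\mathbb E\prod_i(\Theta_i/\widehat\Theta_i)\le1$, and Lemmas 4.2 and 4.3 give $\|\widehat\Theta_i\|_n\le CN^3T^\kappa$.

By Markov's inequality, the bound $\min(1,z)\le\sqrt z$ and the Cauchy–Schwarz inequality, the configuration under consideration has probability at most

$$(MT^{\kappa/2})^{-n/2}\Big(\mathbb E\prod_i\widehat\Theta_i\Big)^{1/2}\le C\big(N^3T^{\kappa/2}/M\big)^{n/2}\le C(T/M)^4 .$$

There are at most $CMT^{-2}$ choices of $B$ and the $I_i$. Summing over these choices and over $T$ gives $CM^{-3}$.

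*Step 2: recursion.* At the first level with $T<T_0$, (5.1) shows that no interval is heavy, outside an event of probability $CM^{-3}$. Let $m_l$ be the maximum of $\mathcal K_I/|I|^{\kappa/2}$ at level $l$. On the remaining event, $m_l\le kM+\frac12m_{l+1}$ at all coarser levels. Hence $m_l\le2kM$. ∎

### 5.2. Interaction after a close approach

Set

$$\Delta_s(z)=L(0,x;s,z)-L(0,0;s,z),\qquad Q=g(0,x)-g(0,0).$$

The function $\Delta_s$ is nondecreasing, and $e^{(\Delta_s-Q)/\nu}$ is the ratio of the densities of $Y_s$ and $X_s$. For $\mathsf e>0$, define the event

$$\mathcal N_{\mathsf e}(s)=\{\Delta_s(X_s)\ge Q-\mathsf e,\ \ \Delta_s(Y_s)\le Q+\mathsf e\}.$$

Fix an integer $m$, and put $I_i=[i/m,(i+1)/m]$.

**Lemma 5.3.** *Let $i\ge2$,  $i+3\le j\le m-2$ and $\alpha>0$. Then*

$$\lim_{\mathsf e\downarrow0}\ \limsup\ \mathbf P\big(\mathcal N_{\mathsf e}(\tfrac{i-1}m),\ \mathcal K_{I_i}\ge\alpha,\ \mathcal K_{I_j}\ge\alpha\big)=0 .$$

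*Proof.* Put $s_0=(i-1)/m$ and $s_1=(i+2)/m$, and assume $\nu\le\mathsf e$.

*Step 1: comparison with a single polymer.* For $q\in\mathbb R$, let $\omega_q$ be the continuous function that vanishes at $q$, has slope $1$ on $[q,q+2\mathsf e]+4\mathsf e\mathbb Z$, and has slope $0$ elsewhere. Then

$$\omega_q(v)\le(v-q)_+,\qquad\omega_q(v)\ge0\ \ (v\ge q-2\mathsf e),\qquad\omega_q(v)\ge v-q\ \ (v\le q+2\mathsf e).$$

Let $\langle\cdot\rangle^q$ be the polymer on $[s_0,1]$ with free right end and initial weight $e^{f_q/\nu}$, where
$$f_q=L(0,0;s_0,\cdot)+\omega_q\circ\Delta_{s_0}.$$
This polymer is $4\mathsf e$-periodic in $q$.

Its partition function is at most $e^{g(0,0)/\nu}+e^{(g(0,x)-q)/\nu}$. When $|q-Q|\le\nu$, this sum is at most four times each of its terms. On $[s_0,1]$, the law $\langle\cdot\rangle^q$ then dominates $\frac14$ times the law of $X$ restricted to $\{\Delta_{s_0}(X_{s_0})\ge Q-\mathsf e\}$. It likewise dominates $\frac14$ times the law of $Y$ restricted to $\{\Delta_{s_0}(Y_{s_0})\le Q+\mathsf e\}$.

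Fix $N\ge1$ and define, with the meeting time counted from $s_0$,

$$\Psi=\mathcal K_{I_i}\mathcal K_{I_j}\,\mathbf 1\{X_{s_0}<Y_{s_0},\ |X_{s_1}|\le N,\ |Y_{s_1}|\le N\}.$$

Integrating the comparison over $|q-Q|\le\nu$ and using periodicity, we obtain

$$\langle\Psi;\,\mathcal N_{\mathsf e}(s_0)\rangle\le\frac8\nu\int_0^{4\mathsf e}\langle\Psi\rangle^q\,dq, \tag{5.2}$$

where both paths on the right have law $\langle\cdot\rangle^q$.

*Step 2: two integrations by parts.* Apply Lemma 4.3 backwards in time on $[s_0,s_1]$, with $B=[-N,N]$ and terminal weight $e^{f_q/\nu}$. Extend the resulting function $\Theta_q$ by constants outside $B$. It is measurable with respect to the noise $\mathcal F_{s_1}$ before time $s_1$.

Both $f_q-L(0,0;s_0,\cdot)$ and $L(0,x;s_0,\cdot)-f_q$ are nondecreasing. By monotonicity, the backward polymers from $(s_1,\pm N)$ lie between point-to-point polymers that end at $(0,0)$ and $(0,x)$. Thus (4.2) gives $\sup_q\mathbb E\Theta_q(N)\le C$, with $C=C(m,N,x)$.

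Let $\psi$ be the trapezoid of $I_j$. For the same reason, $\langle\cdot\rangle^q$ lies between the laws of $X$ and $Y$. Hence $\sup_q|\langle\mathcal A_\psi\rangle^q|\le\mathcal Y$ for some $\mathcal Y$ with $\mathbb E\mathcal Y\le C$.

Given the positions at time $s_1$, the past and the future of the paths are independent. Therefore, by (3.4),

$$\langle\Psi\rangle^q\le\tfrac12\big\langle(\Theta_q(Y_{s_1})-\Theta_q(X_{s_1}))\,c_\psi(X,Y)\big\rangle^q .$$

Apply (3.8) in the slab $[s_1,1]$, conditionally on $\mathcal F_{s_1}$. This gives
$$\mathbb E[\langle\Psi\rangle^q\mid\mathcal F_{s_1}]\le\nu\,\Theta_q(N)\,\mathbb E[\mathcal Y\mid\mathcal F_{s_1}].$$
The factor $\nu$ cancels the one in (5.2). By the Jensen and Cauchy–Schwarz inequalities,

$$\mathbf E\big[\sqrt\Psi;\,\mathcal N_{\mathsf e}(s_0)\big]\le\Big(8\,\mathbb E\mathcal Y\int_0^{4\mathsf e}\mathbb E\Theta_q(N)\,dq\Big)^{1/2}\le C\sqrt{\mathsf e}.$$

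Let $\mathsf e\downarrow0$, and then $N\to\infty$, using (4.2). ∎

**Lemma 5.4.** *One has $\operatorname{Var}g(0,0)\to0$.*

*Proof.* Fix $x>0$, and let $\sigma$ be the first time at which $Y-X\le w$.

*Step 1: a close approach implies $\mathcal N_{\mathsf e}$.* Fix $\mathsf e$ and $m$, and let $r$ be the last point of $w^4\mathbb N$ before $\sigma$. We use the Hölder bound on the paths, and Lemma 4.1 at the $w^{-4}$ grid times. For small $w$ and far along the sequence, they show that, with probability arbitrarily close to one, $\sigma\le1$ implies the following:

* $r$ is bounded away from zero and $X_r$ is bounded, uniformly in $w$;
* $|Y_r-X_r|\le2w$;
* $|\Delta_r(Y_r)-\Delta_r(X_r)|\le Cw^{1/4}\log(1/w)\le\mathsf e/3$.

Put $M_r=e^{(\Delta_r-Q)/\nu}$. The two paths have the same transition kernels. Hence, for deterministic $r\le s$, each of
$$M_r(X_r),\qquad1/M_r(Y_r),\qquad M_r(X_r)/M_s(X_s),\qquad M_s(Y_s)/M_r(Y_r)$$
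has mean one. Since $\nu\to0$, with probability tending to one they are all at most $e^{\mathsf e/3\nu}$, for all positive $r\in w^4\mathbb N$ and $s\in m^{-1}\mathbb N$ with $r\le s\le1$.

Combining these bounds shows that $\mathcal N_{\mathsf e}(s)$ holds for every $s\in m^{-1}\mathbb N\cap[\sigma,1]$.

*Step 2: conclusion.* Take $\mathsf e$ small, and then $w$ small. By Step 1 and Lemma 5.3, with probability arbitrarily close to one, at most three indices $i\le m-2$ with $(i-1)/m\ge\sigma$ satisfy $\mathcal K_{I_i}\ge\alpha$. At most three further intervals meet $(\sigma,1]$. On this event,

$$\mathcal K_{[0,1]}\le C\beta w^{-1-\theta}+6\max_i\mathcal K_{I_i}+m\alpha .$$

Choose $m$ to be a large power of $k$, and $\alpha=m^{-2}$. Lemma 5.2 and $\beta\to0$ show that $\mathcal K_{[0,1]}\to0$ in probability. Lemma 5.2 also gives $\|\mathcal K_{[0,1]}\|_2\le C$, so that $\mathbf E_x\mathcal K_{[0,1]}\to0$.

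For $x\ge1$, the paths stay at distance at least $x/2$ outside an event of probability $Ce^{-cx}$. Hence $\mathbf E_x\mathcal K_{[0,1]}\le C(1+x)^{-1-\theta}$ for all $x>0$, and dominated convergence applies in (3.9). ∎

### 5.3. Proof of Proposition 5.1

Write $g=g(0,0)$. Formula (3.6) with $\psi(r)=r$ gives, for every $\lambda>0$,
$$\lambda\langle|X_1|\rangle\le\nu\log2+\tfrac12\lambda^2+\max_\pm(g\circ S_{\pm\lambda}-g).$$
By Lemma 5.4 and (4.2), $X_1\to0$ in every $L^p$. Jensen's inequality gives

$$\int\mathsf p_\nu(b)F(0,0;1,b)\,db\le g\le\langle F(0,0;1,X_1)\rangle .$$

By Lemma 4.1, $g-F_1\to0$ in $L^1$, and hence $\bar F_1\to0$ in $L^1$. Rescaling time by a fixed factor preserves (5.1). Thus $\bar F_{1/m}\to0$ in $L^1$ for every $m$.

For $m\ge2$ and $0\le j<m$, define the independent variables

$$\Xi_j=\sup_{a,b}\Big(\big|\bar F(\tfrac jm,a;\tfrac{j+1}m,b)\big|-\frac{a^2+b^2}{2m}\Big)_+ .$$

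Lemma 4.1 gives $\|\Xi_j\|_*\le b_m:=Cm^{-\chi}\log m$. It also reduces the supremum to finitely many points, up to an error that is arbitrarily small in probability. By stationarity, $\Xi_j\to0$ in probability. Uniform integrability then gives $\mathbb Ee^{\Xi_j/2b_m}\to1$, so that $\limsup\|\sum_j\Xi_j\|_*\le2b_m$.

The Brownian bridge in the definition of $F_1$ has variance at most $\nu/4$ at all times. By Jensen's inequality, it satisfies $E\exp(\frac1{m\nu}\sum_jX_{j/m}^2)\le\sqrt2$. Decomposing $F_1$ at the times $j/m$, we find

$$|F_1-m\,\mathbb EF_{1/m}|\le\sum_j\Xi_j+\nu .$$

Therefore $\limsup\|\bar F_1\|_*\le Cb_m$ for every $m$. This contradicts $\|\bar F_1\|_*\ge\frac12$. ∎

## 6. Excursions between two polymers

From now on $\beta=1$, $\nu\le1$ and $T_0=\nu^{1/\chi}$. All the estimates of Section 4 hold with constants that depend only on $H$.

Let $X,Y$ be two free polymers from $(0,0)$. Put $g=g(0,0)$ and $D=Y-X$. Let $\ell(s)$ be the length of the component of $\{r\in[0,1]:D_r\ne0\}$ that contains $s$, with $\ell(s)=0$ if $D_s=0$.

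**Proposition 6.1** (Excursion lengths). *Let $s_*<1$ and let $\gamma>0$ be small. Uniformly in $\nu\le1$ and $T_0\le T\le\frac14$,*

$$\limsup_{\varepsilon\downarrow0}\int_0^{s_*}\mathbf P\big(4T\le\ell(s)\le8T\big)\,ds\le C\nu T^{-\chi-10\gamma}. \tag{6.1}$$

*Consequently,*

$$\limsup_{\varepsilon\downarrow0}\int_0^{s_*}\mathbf E\sqrt{\ell(s)}\,ds\le C(s_*)\,\nu. \tag{6.2}$$

The natural width of such an excursion is $w=T^\zeta$. Wider excursions are controlled by the shear identity alone. Thinner ones require (3.8), applied in boxes of width $w$, together with a bound on the number of boxes that compete for the polymer.

### 6.1. Wide excursions

Taking expectations in (3.6) and expanding at $\lambda=0$ gives

$$\mathbf E|D_s-D_r|^2\le2\nu|s-r| . \tag{6.3}$$

Let $r=(s-8T)_+$. If $\ell(s)\le8T$, the paths meet during $[r,s]$. On the event of such a meeting, $D_rD_s$ has mean zero, by exchange. Hence $\mathbf E[D_s^2;\ell(s)\le8T]\le16\nu T$, and

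$$\mathbf P\big(|D_s|>w,\ \ell(s)\le8T\big)\le16\nu T^{-\chi}. \tag{6.4}$$

### 6.2. Competing boxes

Fix $s\le(1+s_*)/2$. Consider the boxes $B=[x_B,x_B+2w]$ with $x_B\in w\mathbb Z$. Let $\langle\cdot\rangle_B$ be the polymer conditioned on $X_s\in B$. Its free energy is
$$g_B=g+\nu\log\langle\mathbf 1_B(X_s)\rangle .$$
Set $\mathsf e=T^{\chi-\gamma}$. A quantity is called *negligible* if it is $O(T^n)$ for every $n$.

**Lemma 6.2.** *For $T\ge T_0$ small enough and $\varepsilon\le w^2/2$,*

$$\sum_{|x_B|\le1/T}\mathbb P(g_B\ge g-3\mathsf e)\le CT^{-7\gamma}.$$

*Proof.* Put $T'=T^{1-6\gamma}$ and $w'=(T')^{\zeta-\gamma}$, and define

$$f_B(r,z)=\frac{20\mathsf e}{T'}\mathbf 1_{[s,s+T']}(r)\,\Gamma_{w'}(z-x_B),\qquad f_B(X)=\int f_B(r,X_r)\,dr .$$

The kernel $R-c(w')^{-\theta}\Gamma_{w'}$ is positive definite. The squared Cameron–Martin norm of $f_B$ is therefore at most $C\mathsf e^2(w')^\theta/T'\le CT^\gamma$. Hence, for every event $\mathcal E$,

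$$\mathbb P(\dot W+f_B\in\mathcal E)\le2\,\mathbb P(\dot W\in\mathcal E)+\text{negligible}. \tag{6.5}$$

After time $s$, the polymer $\langle\cdot\rangle_B$ lies between the free polymers from the two endpoints of $B$. By Lemma 4.2(3), outside an event of negligible probability, $\langle|X_r-x_B|\rangle_B\le w'/2$ for all $r\in[s,s+T']$. Then $\langle f_B(X)\rangle_B\ge10\mathsf e$.

Suppose that, in addition, $g_B\ge g-3\mathsf e$. By Jensen's inequality, adding $f_B$ to the noise raises $g$ by at least $7\mathsf e$. By convexity, the shifted noise then belongs to $\mathcal E_B=\{\langle f_B(X)\rangle\ge7\mathsf e\}$.

For every path, $\sum_Bf_B(X)\le C\mathsf ew'/w$. Thus $\sum_B\mathbb P(\mathcal E_B)\le Cw'/w\le CT^{-7\gamma}$. It remains to sum (6.5) over the $O(T^{-2})$ boxes. ∎

### 6.3. Proof of Proposition 6.1

*Step 1: reduction to thin excursions.* For $s\le1-3T$, let $\mathcal B_s$ be the event that $\ell(s)\le8T$ and that the paths do not meet on $[s,s+3T]$. An excursion of length between $4T$ and $8T$ realizes $\mathcal B_s$ during its first $T$ units of time. The integral in (6.1) is therefore at most $8\int\mathbf P(\mathcal B_s)\,ds$, taken over $s\le\min(s_*+T,1-3T)$.

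Put $I=[s+T,s+2T]$. Let $\mathcal T$ be the event that

* the paths do not meet on $[s,s+3T]$, and $|D_s|\le w$;
* $\sqrt\varepsilon\le|D_r|\le w$ on a subset of $I$ of measure at least $T/4$.

For fixed $\nu$, Lemma A.1(2) and scaling give $\mathbf E\int_0^1\mathbf 1\{|D_r|<\sqrt\varepsilon\}dr\to0$ as $\varepsilon\downarrow0$. Together with (6.4), used at $s$ and at the points of $I$, this yields
$$\mathbf P(\mathcal B_s\setminus\mathcal T)\le C\nu T^{-\chi}+o_\varepsilon(1).$$

*Step 2: an inequality in each box.* We work in the slab $[s,s+3T]$, conditionally on the noise outside it. Apply (3.8) to $\langle\cdot\rangle_B$, with the trapezoid $\psi$ of $I$ and $J(X)=\int_I(X_r-x_B)dr$. We also allow $B=\mathbb R$, with $x_B=0$ and $g_B=g$.

By exchange, the pairs that meet between $r$ and $r'$ contribute nothing to $\langle D_r\phi(D_{r'})\rangle_B$. All other pairs contribute nonnegatively. On $\mathcal T$, the Cauchy–Schwarz inequality and (3.1) give

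$$\int_I|D_r|\,dr\int_I\phi(|D_r|)\,dr\ge cT^2w^{-\theta}.$$

Put $\mathcal Z_B=w^{-2}|\langle J\rangle_B\langle\mathcal A_\psi\rangle_B|$, and note that $T^{-2}w^{2+\theta}=T^{-\chi}$. For every bounded $\varphi\ge0$, which may depend on the outside noise, we obtain

$$\mathbb E\big[\varphi(g_B)\langle\mathbf 1_{\mathcal T}\rangle_B\big]\le C\nu T^{-\chi}\,\mathbb E[\varphi(g_B)\mathcal Z_B]. \tag{6.6}$$

Monotonicity and Lemma 4.2(3) give $\|\mathcal Z_B\|_p\le C_p\log^4(2/T)$ for the bounded boxes, and $\|\mathcal Z_{\mathbb R}\|_p\le C_pw^{-2}$. The choice $B=\mathbb R$, $\varphi=1$ proves (6.1) when $T$ is bounded below. We may thus assume that $T$ is small.

*Step 3: summation over the boxes.* Let $\hat g=\mathbb E_{\rm slab}g$. By Lemma 4.2(2), $\|g-\hat g\|_*\le CT^\chi\log(2/T)$, so that $\mathbb P(|g-\hat g|>\mathsf e)$ is negligible. Inequality (6.6), with $B=\mathbb R$ and $\varphi=\mathbf 1_{(-\infty,\hat g-\mathsf e)}$, therefore gives $\mathbf P(\mathcal T,\ g<\hat g-\mathsf e)\le C\nu$.

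Now let $\varphi(z)=\min(1,e^{(z-\hat g+\mathsf e)/\nu})$. On $\{g\ge\hat g-\mathsf e\}$ we have $\langle\mathbf 1_B(X_s)\rangle\le\varphi(g_B)$. On $\mathcal T$, the points $X_s$ and $Y_s$ lie in a common box. Hence, by (6.6) and Hölder's inequality,

$$\mathbf P(\mathcal T)\le C\nu+\sum_B\mathbb E\big[\varphi(g_B)\langle\mathbf 1_{\mathcal T}\rangle_B\big]\le C\nu+C\nu T^{-\chi-\gamma}\sum_B\big(\mathbb E\varphi(g_B)\big)^{1-\gamma}. \tag{6.7}$$

Formula (3.6), with $\mathcal A_\psi=X_s$ and $\lambda=\pm1$, shows that $(g_B-g+|x_B|)_+$ has bounded norm $\|\cdot\|_*$. Thus $\mathbb E\varphi(g_B)\le Ce^{-c|x_B|}$, and the boxes with $|x_B|>1/T$ contribute $O(1)$ to the last sum.

For the other $O(T^{-2})$ boxes, we use
$$\varphi(g_B)\le\mathbf 1_{\{g_B\ge g-3\mathsf e\}}+\mathbf 1_{\{g>\hat g+\mathsf e\}}+e^{-\mathsf e/\nu},\qquad\mathsf e/\nu\ge T^{-\gamma}.$$
Lemma 6.2 and Hölder's inequality bound their contribution by $CT^{-9\gamma}$. Inserting this into (6.7) proves (6.1).

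*Step 4: proof of (6.2).* Choose $\gamma$ with $10\gamma<\frac12-\chi$, and sum (6.1) over dyadic $T\ge T_0$ with weights $\sqrt{8T}$. Shorter excursions contribute at most $\sqrt{8T_0}\le C\nu$. ∎

## 7. Conclusion: proof of Theorem 2.2 and of Theorem 2.1(2)–(3)

By (3.2), we may take $t=1$.

Let $U^{\nu,\varepsilon}$ be driven by $\dot W*\mathsf p_{\varepsilon/2}$. In Fourier variables, its Wiener chaos kernels are those of $U^\nu$, multiplied by factors that increase to one. Hence $U^{\nu,\varepsilon}\to U^\nu$ in $L^2$. For fixed $\nu$, Lemma A.1 and Jensen's inequality bound its positive and negative moments uniformly in $\varepsilon$. Thus $U^\nu_1(x)>0$ almost surely, and $g(0,x)\to h^\nu(1,x)$ in every $L^p$.

Proposition 5.1 and Lemma 4.2(1) now give
$$\sup_{\nu\le1}\|\bar h^\nu(1,x)\|_*\le C .$$
This proves all the upper bounds in Theorem 2.1(2)–(3).

### 7.1. Stability of the polymer

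We use the coupling (2.1), mollified. The covariance of $\eta$ becomes $\Gamma=\Gamma_\varrho*\mathsf p_\varepsilon\le1$. Let $\pi_s$ and $\pi'_s$ be the densities of $X_s$ in the two environments, for the free polymer from $(0,x)$.

**Lemma 7.1.** *One has $\mathbb E\|\pi_s-\pi'_s\|_{L^1}\le4\sqrt u\,\nu^{-1}\,\mathbf E\sqrt{\ell(s)}$.*

*Proof.* Interpolate by $\eta_\lambda=\eta\cos\lambda+\eta'\sin\lambda$, where $\lambda$ runs over a quarter of the circle. The derivative $\dot\eta_\lambda$ is an independent copy of $\eta_\lambda$. Let $m(a)$ be the polymer mean of $\int\dot\eta_\lambda(r,X_r)dr$ given $X_s=a$. Then

$$\partial_\lambda\pi_s(a)=\frac{\sqrt u}\nu\,\pi_s(a)\int\pi_s(b)\big(m(a)-m(b)\big)\,db .$$

Condition two paths on $X_s=a$ and $Y_s=b$, and let $\mathfrak e$ be their excursion interval that contains $s$. By exchange, the conditional laws of $X_r$ and $Y_r$ are within $2\langle\mathbf 1_{\mathfrak e}(r)\rangle_{a,b}$ of each other in $L^1$. Given the environment, $m(a)-m(b)$ is thus a centered Gaussian variable whose standard deviation is at most

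$$2\Big(\int_0^1\langle\mathbf 1_{\mathfrak e}(r)\rangle_{a,b}^2\,dr\Big)^{1/2}\le2\big\langle\sqrt{\ell(s)}\big\rangle_{a,b},$$

by Minkowski's inequality. Integrate over $a$, $b$ and $\lambda$. ∎

For a family of signed densities, put
$$\|\pi\|^2=\int_0^1\!\!\iint\Gamma(a-b)\pi_s(a)\pi_s(b)\,da\,db\,ds\le\int_0^1\|\pi_s\|_{L^1}^2\,ds .$$

Let $G$ be the regularized version of $G^\nu$. Its Malliavin derivative with respect to $\eta$ is $\sqrt u\,\pi$. Here $\pi=\pi^x$ for the height and $\pi=\pi^x-\pi^y$ for the increment, the superscript denoting the starting point. Set $\hat\pi=\mathbb E[\pi\mid\dot W_0]$. By Lemma 7.1 and (6.2),

$$\limsup_{\varepsilon\downarrow0}\mathbb E\|\pi-\hat\pi\|^2\le\omega(u):=\inf_{s_*<1}\big(C(s_*)\sqrt u+16(1-s_*)\big). \tag{7.1}$$

The function $\omega$ depends on neither $\nu$ nor $\varrho$, and $\omega(u)\to0$ as $u\downarrow0$.

The Gaussian Poincaré inequality in $\eta$ now gives

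$$G=\mathbb E[G\mid\dot W_0]+\sqrt u\,(\mathcal G+\mathcal R),\qquad\limsup_{\varepsilon\downarrow0}\mathbb E\mathcal R^2\le\omega(u). \tag{7.2}$$

Conditionally on $\dot W_0$, the variable $\mathcal G=\eta(\hat\pi)$ is centered Gaussian with variance $\|\hat\pi\|^2$.

### 7.2. Proof of Theorem 2.2

By (6.3),

$$1\ge\mathbb E\|\pi^x\|^2=\int_0^1\mathbf E\,\Gamma(D_s)\,ds\ge1-(\nu+\varepsilon)\varrho^{-2}. \tag{7.3}$$

The two heights are independent and identically distributed given $\dot W_0$. Their mean squared difference is therefore $2u\,\mathbb E(\mathcal G+\mathcal R)^2$. By (7.1)–(7.3), this is $2u(1+O(\sqrt{\omega(u)}))$ when $\varepsilon\downarrow0$ and then $\nu\downarrow0$, uniformly in $\varrho$. ∎

### 7.3. Absence of atoms

We first check that $\|\pi\|$ is rarely small. For the height this follows from (7.3), since $\|\pi^x\|\le1$.

For the increment, write $\|\pi\|^2=\int_0^1n(s)\,ds$, where $0\le n(s)\le2$. By (6.3) and (4.2),
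$$\mathbb E[2-n(s)]\le C_{x,y}\,s+o(1)$$
when $\varepsilon$, $\nu$ and $\varrho$ tend to zero in this order. Integrate over $s\le4\alpha^2$ and apply Markov's inequality. In both cases we obtain $\mathbb P(\|\pi\|\le2\alpha)\le C\alpha^2+o(1)$ for small $\alpha>0$.

For any $\dot W_0$-measurable variable $V$, (7.2) gives

$$\mathbb P(|G-V|<2u)\le\mathbb P(\|\hat\pi\|\le\alpha)+\mathbb P(|\mathcal R|>\alpha^2)+(\alpha^2+2\sqrt u)/\alpha .$$

Let $\varepsilon,\nu,\varrho,u,\alpha$ tend to zero in this order. By (7.1),

$$\lim_{u\downarrow0}\ \limsup_{\varrho\downarrow0}\ \limsup_{\nu\downarrow0}\ \sup_V\ \mathbb P(|G^\nu-V|<2u)=0. \tag{7.4}$$

Now let $(\dot W,G^{\nu_n})$ converge in law to $(\dot W,G)$. Suppose that the conditional law of $G$ has an atom with positive probability. Selecting the leftmost heaviest atom gives a Borel function $\varphi$ with $\mathbb P(G=\varphi(\dot W))=p>0$.

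For each $u>0$, choose a bounded continuous function $\varphi_u$ of finitely many coordinates such that $\mathbb P(|G-\varphi_u(\dot W)|<u)\ge p/2$. By the Portmanteau theorem,
$$\liminf_n\mathbb P\big(|G^{\nu_n}-\varphi_u(\dot W)|<u\big)\ge p/2 .$$

Tested against a fixed test function, $\eta$ has variance $O(\varrho)$. Hence $\varphi_u(\dot W)-\varphi_u(\dot W_0)\to0$ in probability as $\varrho\downarrow0$. The choice $V=\varphi_u(\dot W_0)$ contradicts (7.4). This proves Theorem 2.1(2).

### 7.4. The two parts of the variance

Let $G^\nu=\bar h^\nu(1,x)$. By Theorem 2.2, there is a fixed $u>0$ such that
$$\liminf_{\nu\downarrow0}\mathbb E\operatorname{Var}(G^\nu\mid\dot W_0)\ge u/2\qquad\text{for all }\varrho\le\varrho_0 .$$
Let $\varphi$ be a bounded continuous function of finitely many coordinates. Letting $\varrho\downarrow0$ as above, and using uniform integrability, we obtain $\mathbb E|G-\varphi(\dot W)|^2\ge u/2$. By density, $\mathbb E\operatorname{Var}(G\mid\dot W)\ge u/2$.

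Next, the function $f(r,z)=\mathbf 1_{[0,1]}(r)\Gamma_1(z-x)$ belongs to the Cameron–Martin space of $\dot W$. Let $\mathcal G_f$ be the associated Gaussian variable. Gaussian integration by parts and (4.2) give
$$\mathbb E[G^\nu\mathcal G_f]=\lim_{\varepsilon\downarrow0}\int_0^1\mathbf E\,(\Gamma_1*\mathsf p_{\varepsilon/2})(X_r-x)\,dr\ge c .$$
Approximating $\mathcal G_f$ in $L^2$ by functions $\varphi(\dot W)$ as above, we obtain $\mathbb E[G\mathcal G_f]\ge c$. Hence $\operatorname{Var}\mathbb E[G\mid\dot W]\ge c'>0$. This proves Theorem 2.1(3). ∎

## 8. Above the threshold: proof of Theorem 2.1(1)

Let $1<H<2$. It suffices to treat $h=h^\nu(t,x)$, which is the free energy of a polymer $X$ of length $t$ started at $x$. Constants may depend on $t$ and $x$.

Let $\Phi(X)$ be the vector that represents $\mathcal H(X)$ in the Hilbert space of the noise. Then

$$\Phi(0)=0,\qquad\|\Phi(X)-\Phi(Y)\|^2=\int_0^t|X_r-Y_r|^{2H-2}dr,$$

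and the Malliavin derivative of $h$ is $\langle\Phi(X)\rangle$. The number $b=1+\|\bar h\|_4$ is finite, by Jensen's inequality and $2H-2<2$.

The sheared noise has the original law once its value at $x=0$ is subtracted. Thus (3.6) holds with an additional Gaussian term $\mathcal H(\lambda\psi)$ on its right-hand side.

Take $\psi'=\mathbf 1_{[r,r']}$ and $\lambda=\pm\sqrt{b/(r'-r)}$. The additional term has $L^4$ norm at most $Cb^{(H-1)/2}\le Cb$. The exponential Markov inequality under $\langle\cdot\rangle$ gives

$$\|X_{r'}-X_r\|_4\le C\sqrt{b(r'-r)}. \tag{8.1}$$

The Gaussian Poincaré inequality in $L^4$ then yields
$$b\le1+C\big(\mathbf E\|\Phi(X)\|^4\big)^{1/4}\le Cb^{(H-1)/2}.$$
Hence $b\le C$, uniformly in $\nu\le1$.

By (8.1) and Kolmogorov's criterion, the laws of $X$ under $\mathbf P$ are tight in $C([0,t])$. Since $\Phi$ is continuous, the laws of $\Phi(X)$ are tight, and they have bounded fourth moments.

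Let $\Pi_n$ be finite-rank orthogonal projections increasing to the identity. Let $h_n$ be the conditional expectation of $\bar h$ given the corresponding Gaussian coordinates. By the Poincaré inequality,

$$\sup_{\nu\le1}\mathbb E|\bar h-h_n|^2\le\sup_{\nu\le1}\mathbf E\|(1-\Pi_n)\Phi(X)\|^2\longrightarrow0 .$$

For fixed $n$, the variables $h_n$ are bounded in a finite-dimensional Gaussian Sobolev space $W^{1,2}$, which embeds compactly in $L^2$. The family $(\bar h^\nu(t,x))_{\nu\le1}$ is therefore totally bounded in $L^2(\Omega)$. ∎

# Part III. Appendix

## A. Estimates on bounded time intervals

We use two classical facts.

* *Khas'minskii's lemma.* If a nonnegative continuous additive functional has conditional expected remainder at most $b$ at all times, then its $n$th moment is at most $n!\,b^n$.
* *Ehrhard's inequality* [Eh]. If $F$ is a convex function of a Gaussian field and $N$ is the standard normal distribution function, then $z\mapsto N^{-1}(\mathbb P(F\le z))$ is concave.

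**Lemma A.1.** *Let $\nu=\beta=1$ and $t_0<\infty$. The following bounds are uniform in $\varepsilon$ and in $T\le t_0$.*

1. *One has $\|F_T\|_*\le CT^{1/4}$, and $\mathbb Ee^{nF_T}\le C_n$ for every $n\in\mathbb Z$.*
2. *Consider two polymers in a slab of length $T$, with deterministic boundary measures, and a path functional $\Psi\ge0$. Then $\mathbf E\Psi(X,Y)\le C\sup\|\Psi\|_2$, where the supremum is over pairs of independent Brownian bridges with arbitrary endpoints.*
3. *One has $\|\mathcal K_I\|_p\le C_p$ whenever $|I|\le1$.*

*Proof.* (1) Let $D$ be the difference of two independent bridges of duration $T$, with arbitrary endpoints. By (3.1), $E\,R(D_r)\le C(r\wedge(T-r))^{-\theta/2}$. Hence $E\int_JR(D_r)dr\le C|J|^{1/2}$ for intervals with $|J|\le1$, also conditionally on the past.

By Khas'minskii's lemma on short intervals, $V=\int_0^TR(D_r)dr$ has bounded exponential moments of every order. Moreover, $Ee^{\lambda V}\le1+C\lambda\sqrt T$ when $T\le1$ and $\lambda\sqrt T\le c$.

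The Gaussian moment formula and Hölder's inequality give $\mathbb Ee^{nF_T}\le Ee^{n^2V}$ for $n\ge1$. This bounds the positive moments. Taking $n$ of order $T^{-1/4}$ bounds the upper tail of $F_T$ at the scale $T^{1/4}$.

We also have $\mathbb Ee^{F_T}=1$ and $\operatorname{Var}e^{F_T}\le C\sqrt T$. Use Chebyshev's inequality for small $T$, and the Paley–Zygmund and Markov inequalities otherwise. For some $c_1>0$ and $b=CT^{1/4}$, they give
$$\mathbb P(F_T\le-b)\le1-2c_1,\qquad\mathbb P(F_T\le b)\ge1-c_1 .$$
By Ehrhard's inequality, $\mathbb P(F_T\le-zb)\le Ce^{-cz^2}$ for $z\ge1$. This proves (1).

(2) Normalize the boundary measures, and write $\langle\Psi\rangle$ as a ratio. By Jensen's inequality and (1), each of the two partition functions in the denominator has bounded negative moments.

The second moment of the numerator is an expectation over four bridges of $\Psi(X,Y)\Psi(X',Y')$ times the exponential of their six pair interactions. By Hölder's inequality it is at most $C\sup\|\Psi\|_2^2$. The Cauchy–Schwarz inequality concludes.

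(3) By (2) and Khas'minskii's lemma, it suffices to bound $E\int\phi(D_r)\mathbf 1_{\{r<\tau\}}dr$. Here $D$ is a bridge of duration at most one, with positive starting point and arbitrary endpoint, and $\tau$ is its first zero.

We bound the expected local time of $D$ at a level $z>0$ before $\tau$. By the strong Markov property we may start at $z$, with some remaining duration $T$. The reflection principle then gives the bound

$$\int_0^T\big(\mathsf p_{2r}(0)-\mathsf p_{2r}(2z)\big)\sqrt{\frac T{T-r}}\,dr\le Cz .$$

By (3.1), the required expectation is at most $C+C\int_0^1z^{-\theta}dz<\infty$. ∎
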